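# On squeezing polydiscs into balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the smallest ball into which a polydisc $P(a_1,\dots,a_n)$ with $a_1\le\dots\le a_n\le 2a_1$ embeds symplectically. In dimension four this is the circumscribed ball. We prove that in every dimension $2n\ge 14$, if at most three of the $a_i$ exceed $a_1$, the optimal capacity is $(n-1)a_1+a_n$. Among the long factors, only the longest one counts. The embedding is built from Cayley's hyperdeterminant, and the obstruction comes from the disc potential of a monotone Lagrangian torus. The short factors are needed: in dimension eight the optimal capacity for $P(1,a,a,a)$ is $2+2a$ when $1\le a\le 5/4$.

## 1 Introduction

A volume preserving map can bring a polydisc into any ball of the same volume. Gromov's Nonsqueezing Theorem [Gr] shows that a symplectic map usually cannot. Schlenk [S] proposed to locate the border between the two behaviours by finding the smallest ball that receives a given ellipsoid or polydisc.

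Write $D(a)$ for the open disc of area $a$ and $B^{2n}(A)$ for the open ball of capacity $A$. For $a=(a_1,\dots,a_n)$ with $a_1\le\dots\le a_n$, put $P(a)=D(a_1)\times\dots\times D(a_n)$ and
$$c(a)=\inf\{A \mid P(a)\text{ embeds symplectically in }B^{2n}(A)\}.$$
The inclusion gives $c(a)\le a_1+\dots+a_n$. We call $P(a)$ *round* if $a_n\le 2a_1$. A factor $D(a_i)$ is *long* if $a_i>a_1$, and *short* otherwise.

For round ellipsoids the inclusion is optimal in every dimension [S, Theorem 1]. The four-dimensional ellipsoid problem was solved completely by McDuff and Schlenk [MS]. For round polydiscs in dimension four the inclusion is again optimal, by Hind–Lisi [HL] and Hutchings [Hu]; see [CN, HZ] for later work. In higher dimensions, Guth [Gu] solved the polydisc problem up to dimensional constants, and Cieliebak and Mohnke [CM] proved that $c(1,\dots,1)=n$.

We ask what happens between the cube and the ratio $2$. Our rigidity result charges for the longest factor.

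**Theorem 1.** *For all $n\ge 2$ and all $a$,*
$$c(a)\ \ge\ \min\{(n-1)a_1+a_n,\ (n+1)a_1\}.$$

Our flexibility results say that other long factors can be carried along at no cost.

**Theorem 2A.** $\ c(a_1,a_2,a_3)\le 2a_1+a_3$.

**Theorem 2B.** $\ c(a_1,\dots,a_7)\le 6a_4+a_7$.

Together they give the main result.

**Theorem 3.** *Let $n\ge 7$, and let $P(a)$ be round with at most three long factors. Then*
$$c(a)=(n-1)a_1+a_n .$$
*The same holds for $n\ge3$ if there are at most two long factors.*

For example, the optimal ball for $P(1,1,1,1,2,2,2)$ has capacity $8$, while the circumscribed ball has capacity $10$.

The restriction on the dimension cannot simply be dropped.

**Theorem 4.** *If $1\le a\le 5/4$, then $c(1,a,a,a)=2+2a$.*

Hence for $1<a\le5/4$,
$$c(1,1,1,1,a,a,a)=6+a\ <\ 5+2a=c(1,a,a,a)+3 .$$
So after multiplication by three unit discs, the optimal eight-dimensional embedding is no longer optimal.

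These theorems do not solve the polydisc problem in general. They give no exact values for $a_n>2a_1$, and they leave the following open.

**Question 1.** *Does the formula of Theorem 3 fail for three long factors when $n=5$ and $n=6$?*

**Question 2.** *Does it hold for any given number of long factors once $n$ is large enough?*

The proofs of Theorems 1 and 4 use Tonkonog's quantum periods theorem, which we quote from the preprint [T], and classical facts on monodromy. Section 3 uses no holomorphic curves.

## 2 Rigidity

We normalize $d^c$ by $d^c\log|\zeta|^2=d\theta/2\pi$, where $\theta=\arg\zeta$. For $m\in\mathbb Z^n$ we write $|m|=m_1+\dots+m_n$. The constant term of a Laurent polynomial $G$ is denoted by $\operatorname{ct}G$.

### 2.1 The disc potential of an embedded polydisc

Identify $B^{2n}(A)$ with the complement of a hyperplane in $(\mathbb{CP}^n,\omega)$, where lines have area $A$. Throughout this section we are given a symplectic embedding
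$$P(a)\hookrightarrow \mathbb{CP}^n\qquad\text{with}\qquad A<(n+1)a_1, \tag{1}$$
and we identify $P(a)$ with its image.

Put $s=A/(n+1)$. Since $s<a_1$, the polydisc contains the product $L$ of $n$ centred circles enclosing area $s$.

The group $H_2(\mathbb{CP}^n,L)$ is freely generated by the class $H$ of a line and the classes $\beta_1,\dots,\beta_n$ of the coordinate discs. The class $dH+\sum m_i\beta_i$ has area $((n+1)d+|m|)s$ and Maslov index $2((n+1)d+|m|)$. Thus $L$ is monotone. A class of Maslov index $2$ is determined by its boundary $m\in\mathbb Z^n$, through
$$(n+1)d+|m|=1. \tag{2}$$

Let $n_m\in\mathbb Z$ be the signed count of holomorphic discs in this class whose boundary passes through a generic point of $L$. By monotonicity, it does not depend on the generic compatible almost complex structure used. The *disc potential* of $L$ is the Laurent polynomial
$$W=\sum_m n_m z^m\in\mathbb Z[z_1^{\pm1},\dots,z_n^{\pm1}].$$

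**Theorem** (Tonkonog [T, Theorem 1.1 and Corollary 1.2]). *All monotone Lagrangian tori in a closed monotone symplectic manifold have the same numbers $\operatorname{ct}W^N$, $N\ge2$.*

The Clifford torus in $\mathbb{CP}^n$ has potential $z_1+\dots+z_n+(z_1\cdots z_n)^{-1}$. Also $\operatorname{ct}W=0$ by (2). Therefore, for all $N\geq 0$,
$$\operatorname{ct}W^N=\begin{cases}\dfrac{((n+1)d)!}{(d!)^{n+1}},& N=(n+1)d,\\[2mm] 0,& n+1\nmid N.\end{cases} \tag{3}$$

The polydisc restricts the monomials of $W$. The next lemma is a version of the flux bounds of [EGM] and [STV, Section 2]. We prove it by changing a Kähler form, a device also used by Vianna [V].

**Lemma 2.1.** *If $n_m\neq0$ and $d$ is given by (2), then $\sum_{m_i<0}a_i(-m_i)\le dA$.*

*Proof.* Identify each $D(a_i)$ with $(\mathbb C,\,a_i\,dd^c\log(1+|\zeta_i|^2))$, equivariantly for rotations. On $P(a)\cong\mathbb C^n$ we then have $\omega=dd^c\Phi$ with $\Phi=\sum a_i\log(1+|\zeta_i|^2)$.

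Fix $r_i\in\,]0,a_i[$ and put $\ell=C+\sum r_i\log|\zeta_i|^2$. Choose $C$ so large that $\ell>\Phi+2$ on $L$. The function $\Phi-\ell$ is proper and bounded below on $(\mathbb C^*)^n$.

Let $\Psi$ be a regularized maximum of $\Phi$ and $\ell$ that equals $\max(\Phi,\ell)$ wherever $|\Phi-\ell|\ge1$. Then $\Psi$ is smooth and plurisubharmonic, and $\Psi=\ell$ near $L$. The difference $\chi=\Psi-\Phi$ has compact support in $(\mathbb C^*)^n$. Extend $\chi$ by zero to $\mathbb{CP}^n$.

Choose an $\omega$-compatible $J$ on $\mathbb{CP}^n$ that equals the complex structure of the coordinates $\zeta$ near the support of $\chi$. The closed form $\omega'=\omega+dd^c\chi$ is then nonnegative on $J$-complex lines.

Approximate $J$ by generic structures. Since $n_m\ne0$, Gromov compactness gives a stable $J$-holomorphic disc $u$ in the class $dH+\sum m_i\beta_i$. Along $L$ we have $d^c\chi=\sum(r_i-s)\,d\theta_i/2\pi$. By Stokes' theorem and (2),
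$$0\le\int u^*\omega'=s+\sum(r_i-s)m_i=dA+\sum r_im_i .$$
Now let $r_i\to a_i$ if $m_i<0$, and $r_i\to0$ otherwise. $\square$

For $X\in\mathbb Z_{\ge0}^n$ define the *excess* $e(X)=\sum_i(a_i-a_1)X_i\ge0$.

**Proposition 2.2.** *Under assumption (1),*
$$W=\sum_{i=1}^n\varepsilon_iz_i+\sum_X\nu_Xz^{-X},\qquad \varepsilon_i,\nu_X\in\mathbb Z .$$
*Each $X$ with $\nu_X\neq0$ lies in $\mathbb Z^n_{\ge0}$, has $|X|=(n+1)d-1$ for some $d\ge1$, and satisfies*
$$e(X)+d\big((n+1)a_1-A\big)\le a_1. \tag{4}$$
*In particular,*
$$A\ge na_1+e(X). \tag{5}$$

*Proof.* Let $n_m\ne0$. Write $m=Y-X$, where $X,Y\in\mathbb Z_{\geq0}^n$ have disjoint supports. Lemma 2.1 says that $\sum a_iX_i\le dA$, so $d\ge0$.

If $d=0$, then $X=0$, and $|Y|=1$ by (2). So $z^m$ is one of the $z_i$.

If $d\ge1$, then $a_1|X|\le dA<(n+1)da_1$. On the other hand, $|X|=(n+1)d-1+|Y|$ by (2). Hence $Y=0$. The inequality $\sum a_iX_i\le dA$ now reads
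$$((n+1)d-1)a_1+e(X)\le dA,$$
which is (4). Since $d\ge1$ and $(n+1)a_1-A>0$, (5) follows. $\square$

### 2.2 Every variable occurs

We show next that (3) cannot hold with fewer than $n$ variables. Harder and Kramer-Miller [HKM] bound the number of variables in a diagonal by the size of a Jordan block, and we use the same idea. We need two classical facts.

**(a)** The series
$$F(\xi)={}_nF_{n-1}\Big(\tfrac1{n+1},\dots,\tfrac n{n+1};1,\dots,1;\xi\Big)$$
solves a differential equation of order $n$ on $\mathbb C\setminus\{0,1\}$. Its monodromy representation is irreducible, and the monodromy around $0$ is a single unipotent Jordan block [BH, Proposition 3.3 and Theorem 3.5].

**(b)** Let $Z\to B$ be a smooth algebraic family over a smooth complex curve, not necessarily proper, which is topologically locally trivial. The monodromy $M$ on $H_q(Z_\lambda;\mathbb C)$ around a puncture of $B$ satisfies $(M^N-1)^{q+1}=0$ for some $N\geq1$. This is the monodromy theorem [K, Theorem 14.3], applied after shrinking $B$ and choosing a relative normal crossings compactification.

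**Lemma 2.3.** *Let $n\ge2$. If a Laurent polynomial $G$ in $k$ variables has the constant terms (3), then $k\ge n$.*

*Proof.* Since $\operatorname{ct}G=0$ and $\operatorname{ct}G^{n+1}\ne0$, the polynomial $G$ is not constant. Put
$$\mathbb T=(\mathbb C^*)^k,\qquad Z_\lambda=G^{-1}(\lambda),\qquad U_\lambda=\mathbb T\setminus Z_\lambda .$$
There is a cofinite set $B\subset\mathbb C$ over which the $Z_\lambda$ are smooth and the pairs $(\mathbb T,Z_\lambda)$ form a locally trivial family. We remove from $B$ the point $0$ and the solutions of $\lambda^{n+1}=(n+1)^{n+1}$.

For large $|\lambda|$, expanding in powers of $G/\lambda$ gives
$$f(\lambda):=\frac1{(2\pi i)^k}\int_{|z_1|=\dots=|z_k|=1}\frac{1}{\lambda-G}\,\frac{dz_1}{z_1}\cdots\frac{dz_k}{z_k}
=\frac1\lambda\,F\Big(\big(\tfrac{n+1}\lambda\big)^{n+1}\Big).$$
Let $V$ be the representation of $\pi_1(B)$ spanned by the analytic continuations of $f$. One continues $f$ by transporting the cycle of integration. So $V$ is a subquotient of $H_k(U_\lambda;\mathbb C)$.

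The substitution $\xi=((n+1)/\lambda)^{n+1}$ is a finite cyclic covering of $\mathbb C\setminus\{0,1\}$. The pull-back of the irreducible representation in (a) is therefore semisimple, by Clifford's theorem. A loop around $\lambda=\infty$ acts on it by a power of the monodromy around $\xi=0$, which is again a single unipotent Jordan block. The pull-back is thus also indecomposable, and hence irreducible. Removing further points from the base does not affect this. It follows that $V$ is irreducible of dimension $n$, and that the loop around $\infty$ acts on $V$ by a Jordan block of size $n$.

Consider the Gysin sequence of representations
$$H_{k-1}(Z_\lambda;\mathbb C)\longrightarrow H_k(U_\lambda;\mathbb C)\longrightarrow H_k(\mathbb T;\mathbb C).$$
The last one is trivial and $n\ge2$, so $V$ is a subquotient of $H_{k-1}(Z_\lambda;\mathbb C)$. By (b), a Jordan block of the monodromy on this space has size at most $k$. Hence $n\le k$. $\square$

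*Proof of Theorem 1.* Suppose that $P(a)$ embeds in $B^{2n}(A)$ with $A<(n+1)a_1$.

Assume that no monomial $z^{-X}$ of $W$ has $X_n\ge1$. Then $W$ is a polynomial in $z_n$. So $G=W|_{z_n=0}$ is a Laurent polynomial in $n-1$ variables with $\operatorname{ct}G^N=\operatorname{ct}W^N$ for all $N$. This contradicts (3) and Lemma 2.3.

Thus some $X$ with $\nu_X\neq0$ has $e(X)\ge a_n-a_1$. By (5), $A\ge(n-1)a_1+a_n$. $\square$

### 2.3 Dimension eight

In dimension eight the integrality of the disc counts gives a further obstruction.

**Proposition 2.4.** *If $1<a\le5/4$, then $c(1,a,a,a)\ge2+2a$.*

*Proof.* Suppose that $P(1,a,a,a)$ embeds in $B^8(A)$ with $A<2+2a$. Then $A<9/2$, and Proposition 2.2 applies. Inequality (4) forces $d=1$. Inequality (5) gives
$$(a-1)(X_2+X_3+X_4)\le A-4<2(a-1),$$
so $X_2+X_3+X_4\le1$. Therefore
$$W=\sum_{i=1}^4\varepsilon_iz_i+\frac{\nu_0}{z_1^4}+\sum_{j=2}^4\frac{\nu_j}{z_1^3z_j}$$
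with integer coefficients. Define integers
$$p_0=\nu_0\varepsilon_1^4,\qquad p_j=\nu_j\varepsilon_1^3\varepsilon_j,\qquad
M_l=\sum_{k_2+k_3+k_4=l}\Big(\frac{l!}{k_2!\,k_3!\,k_4!}\Big)^2p_2^{k_2}p_3^{k_3}p_4^{k_4}.$$

A constant monomial of $W^{5d}$ uses each of $z_j$ and $z_1^{-3}z_j^{-1}$ the same number $k_j$ of times. If $l=k_2+k_3+k_4$, it uses $z_1^{-4}$ exactly $d-l$ times and $z_1$ exactly $4d-l$ times. Hence
$$\operatorname{ct}W^{5d}=\sum_{l=0}^d\frac{(5d)!}{(d-l)!\,(4d-l)!\,(l!)^2}\,p_0^{d-l}M_l .$$
Comparing with (3), we find for all $d\geq1$
$$\sum_{l=0}^d\binom dl\binom{4d}l\,p_0^{d-l}M_l=\frac{(4d)!}{(d!)^4}. \tag{6}$$
For $d=1$ and $d=2$ this reads
$$p_0+4M_1=24,\qquad p_0^2+16p_0M_1+28M_2=2520. \tag{7}$$

Let $q=4d-1\ge7$ be prime. Then $q$ divides the right side of (6), and it divides $\binom{4d}{l}$ for $2\le l\le d$. Since $4d\equiv1 \pmod q$, multiplying (6) by $4$ gives
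$$p_0^{d-1}(4p_0+M_1)\equiv0\pmod q.$$
There are infinitely many such primes, so $p_0(4p_0+M_1)=0$.

If $M_1=-4p_0$, then (7) gives $-15p_0=24$, which is impossible for an integer. So $p_0=0$, and (7) gives $M_1=6$ and $M_2=90$. But the $p_j$ are real and $M_1=p_2+p_3+p_4$, so
$$M_2=M_1^2+2(p_2p_3+p_2p_4+p_3p_4)\le\tfrac53M_1^2=60 .$$
This is a contradiction. $\square$

## 3 Flexibility

Our embeddings are not obtained by folding. We choose nonlinear coordinates on $\mathbb C^n$ in which polynomials of unexpectedly low degree are close to monomials.

### 3.1 From polynomials to embeddings

The following criterion is a variant of the toric degeneration constructions of Kaveh [Kv] and Witt Nyström [WN]. We give a proof because our target is the ball and not its compactification.

Let $x_1,\dots,x_n$ be the standard coordinates on $\mathbb C^n$. Let $z_1,\dots,z_n$ be *polynomial coordinates*, meaning that $x\mapsto z$ is a polynomial map with polynomial inverse. Assign to each $z_i$ an integer weight $w_i\ge0$.

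The *degree* of a polynomial always refers to the variables $x$. We say that a polynomial $F$ has *exponent* $\alpha\in\mathbb Z^n_{\ge0}$ if, when $F$ is written in the variables $z$, its part of lowest weight is a nonzero multiple of the single monomial $z^\alpha$. We denote this lowest weight by $w(F)$. Exponents add under multiplication.

**Proposition 3.1.** *Let $F_1,\dots,F_N$ be polynomials, where $F_j$ has degree at most $d_j\geq 1$ and exponent $\alpha_j$. Assume that every unit vector occurs among the $\alpha_j$. Put*
$$\Delta=\operatorname{conv}\{0,\ \alpha_1/d_1,\dots,\alpha_N/d_N\}.$$
*If $[0,a_1]\times\dots\times[0,a_n]\subset A\Delta$, then $c(a)\le A$.*

*Proof.* Let $D$ be a common multiple of the $d_j$. Let $\mathcal F$ be the finite set of products $\prod F_j^{k_j}$ with $\sum k_jd_j\le D$, including the empty product $1$. The set $\mathcal A$ of their exponents contains $0$ and the unit vectors, and its convex hull is $D\Delta$.

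**Step 1. A family of balls.** For $\delta>0$ put
$$\Phi_\delta=\frac AD\log\Big(\sum_{F\in\mathcal F}\big|\delta^{-w(F)}F\big|^2+\delta^2(1+|x|^2)^D\Big).$$
The argument of the logarithm is a sum of squared moduli of polynomials that span all polynomials of degree at most $D$. So $dd^c\Phi_\delta$ extends to a Kähler form on $\mathbb{CP}^n$ for which lines have area $A$.

Join this form linearly to the Fubini–Study form of the same class. All forms on the segment are Kähler, so the hyperplane at infinity is symplectic for all of them. Moser's isotopy can therefore be chosen to preserve this hyperplane [MP, Corollary 4.1.B]. Hence $(\mathbb C^n,dd^c\Phi_\delta)$ is symplectomorphic to $B^{2n}(A)$.

**Step 2. The limit.** Pass to the coordinates $\zeta_i=\delta^{-w_i}z_i$. As $\delta\to0$, each $\delta^{-w(F)}F$ converges to a nonzero multiple of $\zeta^\alpha$, where $\alpha$ is the exponent of $F$. The functions $x_i$ stay bounded on compact sets, because $w_i\ge0$. Thus, in $C^\infty_{\rm loc}(\mathbb C^n)$,
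$$\Phi_\delta\longrightarrow\Phi_0=\frac AD\log\sum_{\alpha\in\mathcal A}b_\alpha|\zeta^\alpha|^2,\qquad b_\alpha>0 .$$
The form $dd^c\Phi_0$ is Kähler, since $\mathcal A$ contains $0$ and the unit vectors.

Let $K\subset\mathbb C^n$ be compact. Apply Moser's method to the segment from $dd^c\Phi_0$ to $dd^c\Phi_\delta$, with the primitive $d^c(\Phi_\delta-\Phi_0)$. The resulting vector field tends to zero on compact sets as $\delta\to0$. For small $\delta$ its flow is therefore defined up to time $1$ near $K$. By Step 1, a neighbourhood of $K$ in $(\mathbb C^n,dd^c\Phi_0)$ embeds symplectically in $B^{2n}(A)$.

**Step 3. The limit contains the polydisc.** Regard $\Phi_0$ as a function of the variables $|\zeta_i|^2$. Its partial derivatives $\partial_i\Phi_0$ are positive. Put $\mu_i=|\zeta_i|^2\partial_i\Phi_0$, so that $d^c\Phi_0=\sum\mu_i\,d\theta_i/2\pi$. The smooth map
$$\psi(\zeta)=\Big(\zeta_i\sqrt{\partial_i\Phi_0/\pi}\Big)_{i=1}^n$$
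preserves the angles $\theta_i$ and satisfies $\pi|\psi_i|^2=\mu_i$. So it pulls back the standard symplectic form to $dd^c\Phi_0$.

Fix $I\subset\{1,\dots,n\}$, and consider the stratum on which $\zeta_i\ne0$ exactly for $i\in I$. There $\Phi_0$ is a strictly convex function of the variables $\log|\zeta_i|^2$, $i\in I$, with gradient $\mu$. As for any logarithm of a sum of exponentials, this gradient is a bijection onto the interior, in $\mathbb R^I$, of
$$\tfrac AD\operatorname{conv}(\mathcal A\cap\mathbb R^I)=A\Delta\cap\mathbb R^I .$$
Hence $\psi$ is injective. By hypothesis this interior contains $\prod_{i\in I}\,]0,a_i[$ for every $I$, so the image of $\psi$ contains $P(a)$.

For $\lambda<1$, the closure of $P(\lambda a)$ is compact in $P(a)$. By Step 2, $P(\lambda a)$ embeds in $B^{2n}(A)$. So $\lambda c(a)\le A$ for all $\lambda<1$. $\square$

We shall check the hypothesis by means of an obvious consequence of convexity:
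$$\sum k_j\alpha_j\in A\Delta\quad\text{whenever the }k_j\ge0\text{ are real and }\sum k_jd_j\le A. \tag{8}$$
We write $t^I=\prod_{i\in I}t_i$, and $\mathbf 1_I$ for the exponent of this monomial.

### 3.2 Two long factors

This case is an affine version of Biran's decomposition of $\mathbb{CP}^3$ along a quadric [B].

*Proof of Theorem 2A.* By scaling and inclusion, it is enough to show that $c(1,a,a)\le2+a$ for $a\ge1$.

Denote the standard coordinates on $\mathbb C^3$ by $x_1,x_2,x_{12}$. Take the polynomial coordinates
$$y=x_{12}-x_1x_2,\qquad t_1=x_1,\qquad t_2=x_2,$$
with weights $1,0,0$. The linear polynomials $x_1$, $x_2$ and $x_{12}=t_1t_2+y$ have the exponents of $t_1$, $t_2$ and $t_1t_2$. The polynomial $y$ has degree $2$.

A vertex of $[0,1]\times[0,a]^2$ has the form $(\eta,a\mathbf 1_I)$ with $\eta\in\{0,1\}$. By (8) it lies in $(2+a)\Delta$. Now apply Proposition 3.1. $\square$

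### 3.3 Three long factors

Denote the standard coordinates on $\mathbb C^7$ by $x_I$, where $I$ runs through the nonempty subsets of $\{1,2,3\}$. Put $x_\emptyset=1$. Below, $\{i,j,k\}=\{1,2,3\}$, and sums run over the three choices of $i$. Define
$$t_i=x_i,\qquad y_{jk}=x_{jk}-x_jx_k,\qquad v=x_{123}-\sum x_ix_{jk}+2x_1x_2x_3 .$$
These are polynomial coordinates, because
$$x_{jk}=t_jt_k+y_{jk},\qquad x_{123}=t_1t_2t_3+\sum t_iy_{jk}+v. \tag{9}$$
We give each $t_i$ weight $0$, each $y_{jk}$ weight $3$, and $v$ weight $5$.

The product $y_{12}y_{13}y_{23}v$ has degree $9$, which is too large for our purpose. The saving comes from the polynomial
$$Q=v^2+4y_{12}y_{13}y_{23}.$$
This is Cayley's hyperdeterminant of the $2\times2\times2$ tensor $(x_I)$, written in cumulants as in [SZ].

**Lemma 3.2.**

1. *Each $x_I$ has degree at most $1$ and the exponent of $t^I$.*
2. *$Q$ has degree at most $4$ and the exponent of $y_{12}y_{13}y_{23}$.*
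3. *For each $I\subset\{1,2,3\}$ there is a polynomial $T_I$ of degree at most $3$ with the exponent of $v\,t^I$.*

*Proof.* Part 1 follows from (9).

For part 2, the terms of degree $6$ and $5$ in $v^2$ are
$$4(x_1x_2x_3)^2-4x_1x_2x_3\sum x_ix_{jk}.$$
Those in $4\prod(x_{jk}-x_jx_k)$ are their negatives. So $Q$ has degree at most $4$. The two summands of $Q$ have weights $10$ and $9$, which gives the exponent.

For part 3, let $\mathcal E=\sum_{J\neq\emptyset}x_J\,\partial/\partial x_J$ be the Euler operator. Since $Q$ has degree at most $4$, the eight polynomials
$$T_\emptyset=\frac{\partial Q}{\partial x_{123}},\qquad T_{\{i\}}=\frac{\partial Q}{\partial x_{jk}},\qquad T_{\{j,k\}}=\frac{\partial Q}{\partial x_i},\qquad T_{\{1,2,3\}}=\mathcal EQ-4Q$$
have degree at most $3$.

Let $\partial$ be one of the eight derivations used here. Then
$$\partial Q=2v\,\partial v+4\,\partial(y_{12}y_{13}y_{23}).$$
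By the Leibniz rule, the second summand is a sum of multiples of products of two $y$'s. All its terms thus have weight at least $6$. For the first summand we compute
$$\frac{\partial v}{\partial x_{123}}=1,\qquad \frac{\partial v}{\partial x_{jk}}=-t_i,\qquad \frac{\partial v}{\partial x_i}=t_jt_k-y_{jk},\qquad \mathcal Ev=t_1t_2t_3-\sum t_iy_{jk}+v .$$
Finally, the terms of $4Q$ have weight at least $9$. In each case the part of $T_I$ of lowest weight is therefore $\pm2v\,t^I$, of weight $5$. $\square$

*Proof of Theorem 2B.* By scaling and inclusion, it is enough to show that $c(1,1,1,1,a,a,a)\le6+a$ for $a\ge1$.

Order the coordinates as $(y_{12},y_{13},y_{23},v,t_1,t_2,t_3)$. Apply Proposition 3.1 to the polynomials $x_I$, $y_{jk}$, $T_I$ and $Q$, with degree bounds $1$, $2$, $3$ and $4$. Every unit vector occurs among their exponents, that of $v$ coming from $T_\emptyset$.

A vertex of $[0,1]^4\times[0,a]^3$ has the form $(\eta,\sigma,a\mathbf 1_I)$, where $\eta\in\{0,1\}^3$ and $\sigma\in\{0,1\}$. The exponent $(\eta,0,0)$ is realized in degree at most $4$. Indeed, if $\eta$ has at most two nonzero entries we take the product of the corresponding $y_{jk}$, and otherwise we take $Q$.

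If $\sigma=0$, add $a$ times the exponent of $x_I$. The total degree is at most $4+a$.

If $\sigma=1$, add the exponent $(0,1,\mathbf 1_I)$ of $T_I$, and then $a-1$ times the exponent of $x_I$. The total degree is at most
$$4+3+(a-1)=6+a .$$

By (8), all vertices lie in $(6+a)\Delta$. So the whole box does, and Proposition 3.1 gives the claim. $\square$

### 3.4 Summary

The product of balls of capacities $A$ and $A'$ lies in the ball of capacity $A+A'$. If the factors of a polydisc are divided into groups, then $c$ of the polydisc is therefore at most the sum of the values of $c$ on the groups.

*Proof of Theorem 3.* Since $a_n\le2a_1$, Theorem 1 gives $c(a)\ge(n-1)a_1+a_n$.

Suppose that $n\ge7$ and that at most three factors are long. Group the last three factors with four of the others, all of which are short. By Theorem 2B,
$$c(a)\le(6a_1+a_n)+(n-7)a_1=(n-1)a_1+a_n .$$

Suppose that $n\ge3$ and that at most two factors are long. Group the last two factors with the first one. By Theorem 2A,
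$$c(a)\le(2a_1+a_n)+(n-3)a_1=(n-1)a_1+a_n . \qquad\square$$

*Proof of Theorem 4.* Theorem 2A gives $c(1,a,a,a)\le c(1,a,a)+a\le2+2a$. The reverse inequality is Proposition 2.4 for $a>1$, and Theorem 1 for $a=1$. $\square$

**Remark.** Section 2 only used an embedding into $\mathbb{CP}^n$. So Theorems 3 and 4 also determine the smallest projective space that receives these polydiscs.
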